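# Quantisation and the stability of Fourier–Mukai transforms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a polarised complex abelian variety, or a smooth subvariety of one, and let $L$ be the induced ample bundle. We prove that a torsion-free sheaf $V$ on $X$ is Gieseker stable if and only if the Fourier–Mukai transform of $V\otimes L^k$ is slope stable for large $k$. The threshold for $k$ is uniform in bounded families. Preservation of stability in large degree was known for curves in their Jacobians and for abelian surfaces. For an arbitrary ample bundle $L$ we show that the answer is governed by Donaldson's J-equation. The proof adapts Fine's method for quantising the Hessian of Mabuchi energy. It shows that the projection onto a destabilising subsheaf is asymptotically a Toeplitz operator, whose symbol defines a subsheaf on $X$.

**Contents**

1. Introduction
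2. Asymptotics of the second fundamental form
3. Strategy of the proof of Theorem 2
4. A collection of estimates
5. Convergence of the eigenvalues
6. An asymptotic upper bound on degrees
7. Approximation by transforms of subsheaves
8. Completing the proof of Theorem 2

## 1 Introduction

### 1.1 Background

The subject of this paper is the question of whether Mukai's Fourier transform [Mu2] carries stable sheaves to stable sheaves. We first recall the construction and what is known about it.

Let $A$ be a complex abelian variety of dimension $g$, with dual $\hat A$ and Poincaré bundle $\mathcal P$. Let $X\subset A$ be a connected smooth subvariety of dimension $n\geq1$, possibly $A$ itself, and let $L\to X$ be ample. If $V$ is a coherent sheaf on $X$ and $k$ is large, the transform of $V\otimes L^k$ is a vector bundle $\Phi_kV\to\hat A$ with fibres
$$(\Phi_kV)_x=H^0(X,V\otimes L^k\otimes\mathcal P_x).$$
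When $V$ is a line bundle, $\Phi_kV$ is called a *Picard bundle*. The transform is an equivalence of derived categories, so it preserves simplicity. Stability is harder, because most subsheaves of $\Phi_kV$ do not come from subsheaves of $V$.

For elliptic curves, preservation of stability goes back to Atiyah [At]. For a curve in its Jacobian, Kempf [Ke] and Ein and Lazarsfeld [EL] proved that Picard bundles are stable. Hein and Ploog [HP] treated all stable bundles of slope greater than $2g-1$ (see also [BBN]). For abelian surfaces, Yoshioka [Yo] proved that stability is preserved once the degree is large enough.

In higher dimensions, semihomogeneous bundles are understood through work of Mukai [Mu1]. On abelian threefolds, Maciocia and Piyaratne [MP, Pi] describe the action of the transform on certain Bridgeland stability conditions. To our knowledge, the problem of deciding when $\Phi_kV$ is stable for large $k$ has remained open for abelian varieties of dimension at least three, and for proper subvarieties of dimension at least two.

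Our approach comes from Fine's paper [Fi]. Fine considers the Hessian of balancing energy, a quadratic form on the Hermitian endomorphisms of $H^0(X,L^k)$. Using the asymptotics of a second fundamental form, he shows that this Hessian controls derivatives of the symbol of an endomorphism. He also shows that the symbol map is nearly isometric wherever the Hessian is small. It follows that the low eigenvalues, multiplied by $k^2$, converge to those of a differential operator on $X$. Keller, Meyer and Seyyedali [KMS] later applied the method to the Laplacian of a vector bundle.

We carry out the same two steps for the Hessian of Donaldson's functional on a Picard bundle. The link with stability is that this Hessian is small on the orthogonal projection onto a destabilising subsheaf.

The results are stated in §1.2 and some consequences are drawn in §1.3. The theorems we quote are collected in §1.4. The remaining sections contain the proofs.

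### 1.2 Overview of results

Fix an ample line bundle $\Theta$ on $A$, and let $\theta\in c_1(\Theta)$ be the translation-invariant Kähler form. Slopes on $\hat A$ are taken with respect to the dual flat metric, whose class is a multiple of the dual polarisation. Up to scale, every polarisation of $\hat A$ arises in this way.

**Theorem 1.** *Let $L=\Theta|_X$, and fix a bounded family of non-zero torsion-free sheaves on $X$. There is an integer $k_0$ such that, for every $V$ in the family and every $k\geq k_0$, the bundle $\Phi_kV$ is slope stable if and only if $V$ is Gieseker stable. The same holds with "semistable" in place of "stable".*

When $L$ is unrelated to $\Theta$, an obstruction appears which is invisible on curves. Write $P_V(k,t)$ for the Euler characteristic of $V\otimes L^k\otimes\Theta^t$. With the normalisation of §2.1, the slope of $\Phi_kV$ is the rational function
$$\mu_k(V)=-\frac{\partial_tP_V(k,0)}{P_V(k,0)}.\tag{1}$$
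Call a torsion-free sheaf $V$ *$(L,\Theta)$-stable* if every saturated subsheaf $0\neq W\subsetneq V$ satisfies $\mu_k(W)<\mu_k(V)$ for large $k$. Semistability is defined with $\leq$. For an irreducible subvariety $Z\subset X$ of dimension $l\geq1$, put
$$c_Z=l\,\frac{\Theta\cdot L^{l-1}\cdot Z}{L^l\cdot Z},\qquad c=c_X.$$

**Theorem 2.** *Let $L$ be any ample line bundle on $X$.*

1. *Suppose that $c_Z<c$ for all $Z\neq X$. Given a bounded family of non-zero torsion-free sheaves, there is an integer $k_0$ such that, for every $V$ in the family and every $k\geq k_0$, the bundle $\Phi_kV$ is slope (semi)stable if and only if $V$ is $(L,\Theta)$-(semi)stable.*
2. *Suppose that $c_Z>c$ for some $Z$. Then for every non-zero torsion-free $V$, and all large $k$, the bundle $\Phi_kV$ fails to be slope semistable.*

Theorem 1 is a special case. If $L=\Theta|_X$ then $c_Z=\dim Z$, and
$$\mu_k(V)-\mu_k(W)=\frac{d}{dk}\log\frac{p_W(k)}{p_V(k)},$$
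where $p$ denotes the reduced Hilbert polynomial. The ratio $p_W/p_V$ tends to $1$. It is therefore eventually strictly increasing precisely when it is eventually less than $1$, and it is constant precisely when $p_W=p_V$.

The hypothesis of part 1 is the criterion for the existence of a Kähler form $\omega\in c_1(L)$ solving the J-equation $\operatorname{tr}_\omega\theta=c$ of Donaldson [Do]; see Theorem 6. Such a solution gives an $L^2$-metric on the Picard bundle $E_k=\Phi_k\mathcal O_X$.

The Hessian of Donaldson's functional on $E_k$ is the form $\int_{\hat A}|\bar\partial S|^2$ on Hermitian endomorphisms $S$. Write $\nu_{0,k}\leq\nu_{1,k}\leq\cdots$ for its eigenvalues. The Hessian of the J-functional is the form $\int_X|\nabla_\omega^{1,0}f|^2_\theta$ on real functions $f$. Write $\lambda_0\leq\lambda_1\leq\cdots$ for its eigenvalues. Our estimates give the following counterpart of [Fi, Theorem 3].

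**Theorem 3.** *If $\omega$ solves the J-equation then $k^2\nu_{i,k}\to\lambda_i$ for each $i$.*

A different quantisation of the J-equation, by balanced embeddings, is due to Dervan and Keller [DK].

We do not treat singular $X$, nor the borderline case in which all $c_Z\leq c$ and equality holds for some $Z\neq X$. Our $k_0$ is not effective, whereas the results for curves and surfaces cited above come with explicit bounds.

### 1.3 Applications

A sheaf of rank one is automatically $(L,\Theta)$-stable. So the stability of Picard bundles is decided by intersection numbers, and both outcomes occur.

**Corollary 4.** *If the J-equation has a solution in $c_1(L)$ then $E_k$ is slope stable for all large $k$. On the other hand, if $X$ is a surface containing an irreducible curve $Z$ with $Z^2<0$, there is an ample $L$ for which $E_k$ is unstable for all large $k$.*

*Proof.* The first statement follows from Theorems 2 and 6. For the second, let $L_t=\Theta+tZ$, with $t$ rational and $0\leq t<\Theta\cdot Z/|Z^2|$. We have $L_t\cdot Z>0$ and $L_t^2\geq\Theta\cdot L_t>0$. Hence $L_t$ is ample by Nakai's criterion, and $c\leq2$. Meanwhile $c_Z\to\infty$ as $t$ approaches the end of the interval. Now apply part 2 of Theorem 2 to a multiple of $L_t$. ∎

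An example is the diagonal in $C\times C\subset\operatorname{Jac}(C)^2$, where $C$ is a curve of genus at least two.

**Corollary 5.** *Let $X=A$ and $L=\Theta$.*

1. *If $V$ is torsion-free and $k$ is large, $\Phi_k$ takes the Harder–Narasimhan filtration of $V$ for Gieseker stability to that of $\Phi_kV$ for slope stability.*
2. *Fix a Hilbert polynomial. For large $k$, $\Phi_k$ is an open immersion from the moduli space of Gieseker stable torsion-free sheaves on $A$ into the moduli space of slope stable vector bundles on $\hat A$.*

*Proof.* For part 1, the transforms of the graded pieces are semistable by Theorem 1, and their slopes decrease by the calculation following Theorem 2. For part 2, the sheaves in question form a bounded family, so Theorem 1 gives a morphism of moduli spaces. The transform is an equivalence, also in families [Mu3]. The morphism is therefore injective and identifies deformation functors, so it is an open immersion. ∎

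By the Donaldson–Uhlenbeck–Yau theorem, every Gieseker stable torsion-free sheaf on $A$, locally free or not, is thus encoded by a smooth Hermitian–Einstein connection on $\hat A$. This may be compared with Wang's description of Gieseker stable bundles by balanced metrics [Wa].

### 1.4 Technical background

The first result we quote was conjectured by Lejmi and Székelyhidi [LS]. After Chen [Ch] proved a uniform version, it was established by Datar and Pingali [DP] for projective manifolds and by Song [So] in general.

**Theorem 6.** *There is a Kähler form $\omega\in c_1(L)$ with $\operatorname{tr}_\omega\theta=c$ if and only if $c_Z<c$ for every irreducible subvariety $Z$ with $0<\dim Z<n$.*

The second is due to Uhlenbeck and Yau [UY]; see also [Po].

**Theorem 7.** *On a compact Kähler manifold, orthogonal projection identifies the saturated subsheaves of a Hermitian holomorphic bundle with the endomorphisms $\pi$ of class $L^2_1$ satisfying $\pi=\pi^*=\pi^2$ and $(1-\pi)\bar\partial\pi=0$.*

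Such a subsheaf is a subbundle away from a set of codimension at least two. Its first Chern form there is integrable and represents its first Chern class, so its degree is given by the usual Chern–Weil formula.

Next, let $\rho_k$ be the Bergman function of $L^k\otimes\mathcal P_x$, for the volume form $\omega^n/n!$ and the flat metric on $\mathcal P_x$. We need only the leading term of its expansion [MM, Theorem 4.1.1]:
$$k^{-n}\rho_k\to1\quad\text{uniformly on }\hat A\times X.\tag{2}$$

Finally we use the following standard facts about boundedness; see [Gr] and [HL, §1.7].

**Lemma 8.**

1. *A bounded family has finitely many polynomials $P_V$. For large $k$, the higher cohomology of $V\otimes L^k\otimes\mathcal P_x$ vanishes for all its members $V$ and all $x$.*
2. *Duals of members of a bounded family form a bounded family. So do kernels and cokernels of homomorphisms between members.*
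3. *There are $a$ and $m$ such that every member is a quotient of $(L^{-a})^{m}$, and every torsion-free member is a subsheaf of $(L^a)^{m}$.*
4. *The saturated subsheaves of torsion-free members, with $L$-degree bounded below, form a bounded family. So do the effective divisors of bounded $L$-degree.*

### 1.5 A note on conventions

An exponent $m$ as in $\mathcal O^m$, $E_k^m$ or $(L^a)^m$ denotes a direct sum. We write $N_k=h^0(X,L^k)$. The letter $C$ stands for various constants independent of $k$. Sequences are indexed by an infinite set of values of $k$, and a sequence of sheaves on $\hat A$ is *negligible* if the ranks are $o(k^n)$. A homomorphism of sheaves on $X$ and its transform are denoted by the same letter.

Except in the proof of part 2 of Theorem 2, we fix a metric $e^{-\varphi}$ on $L$ whose curvature
$$\omega=\frac i{2\pi}\omega_{a\bar b}\,dy^a\wedge d\bar y^b,\qquad\omega_{a\bar b}=\partial_a\partial_{\bar b}\varphi,$$
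solves the J-equation. For a $(0,1)$-form $\alpha$ we put $\alpha^\sharp=\omega^{a\bar b}\alpha_{\bar b}\partial_a$ and $|\alpha|^2=\bar\alpha(\alpha^\sharp)$. Integrals over $X$ use $\omega^n/n!$, and integrals over $\hat A$ use the invariant probability measure.

For an operator $Y$, $|Y|$ is the Hilbert–Schmidt norm. An error term $O(k^{-a})$ in an identity between operators is measured in the operator norm, uniformly over $\hat A$.

## 2 Asymptotics of the second fundamental form

### 2.1 The Picard bundle inside a flat bundle

We use the description of the transform familiar from Nahm's construction [BvB]. Choose linear coordinates $z_j$ on the universal cover of $A$ with $\theta=\frac i{2\pi}\sum dz_j\wedge d\bar z_j$. For $x\in\mathbb C^g$, the bundle $\mathcal P_x$ is the trivial Hermitian line bundle with the operator $\bar\partial_x=\bar\partial+\sum x_j\,d\bar z_j$. Then $\hat A$ is the quotient of $\mathbb C^g$ by the lattice of those $\xi$ for which
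$$u_\xi=\exp(\bar\xi\cdot z-\xi\cdot\bar z)$$
is a function on $A$. Multiplication by $u_\xi$ identifies $\mathcal P_x$ with $\mathcal P_{x+\xi}$.

A bundle on $\hat A$ with curvature $\sum R_{j\bar l}\,dx_j\wedge d\bar x_l$ is assigned the degree $\int_{\hat A}\sum\operatorname{tr}R_{j\bar j}$. The curvature of $\mathcal P$ is $\sum(dx_j\wedge d\bar z_j-d\bar x_j\wedge dz_j)$, so the same contraction takes $\frac12c_1(\mathcal P)^2$ to $-\theta$. Grothendieck–Riemann–Roch now gives $\deg\Phi_kV=-\partial_tP_V(k,0)$, which proves (1).

Let $\Pi=\Pi_x$ be the orthogonal projection of $L^2(X,L^k)$ onto $(E_k)_x=\ker\bar\partial_x$. Let $\Box$ be the Laplacian of $\bar\partial_x$ on $(0,1)$-forms. Given a $\bar\partial$-closed $(0,1)$-form $\alpha$ on $X$, put
$$B_\alpha=\bar\partial_x^*\,\Box^{-1}\alpha\,\Pi .$$
For a holomorphic section $s$, the section $u=B_\alpha s$ is the solution of $\bar\partial_xu=\alpha s$ orthogonal to $(E_k)_x$. In particular, for a function $f$,
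$$(1-\Pi)f\,\Pi=B_{\bar\partial f}.\tag{3}$$

Write $\partial_j=\partial/\partial x_j$. Differentiating $\bar\partial_x\Pi=0$ with respect to $\bar x_j$ and taking adjoints gives $(\partial_j\Pi)(1-\Pi)=0$. Differentiating with respect to $x_j$ gives $\bar\partial_x(\partial_j\Pi)=-d\bar z_j\,\Pi$. Since $\Pi(\partial_j\Pi)\Pi=0$, we find
$$\beta_j:=\partial_j\Pi=-B_{d\bar z_j}.\tag{4}$$
This is the second fundamental form of $E_k$ in the flat bundle with fibre $L^2(X,L^k)$. By the Gauss equation, the contracted curvature $\sum R_{j\bar j}$ of $E_k$ is $-\sum\beta_j^*\beta_j$. (Compare Berndtsson [Be].)

### 2.2 The leading term

Let $T_f=\Pi f\,\Pi$ be the Toeplitz operator of a function $f$ on $X$. Since $f$ commutes with each $u_\xi$, this is a section of $\operatorname{End}E_k$ over $\hat A$. The next lemma belongs to the standard Toeplitz calculus [MM], but it has a short direct proof.

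**Lemma 9.** *For fixed $\bar\partial$-closed forms $\alpha$ and $\alpha'$,*
$$B_\alpha=-k^{-1}\nabla_{\alpha^\sharp}\Pi+O(k^{-1}),\qquad B_{\alpha'}^*B_\alpha=k^{-1}T_{(\alpha,\alpha')}+O(k^{-2}),$$
*where $\nabla$ is the Chern connection of $L^k\otimes\mathcal P_x$.*

*Proof.* Because $\mathcal P_x$ is flat, the Bochner–Kodaira formula reads
$$\langle\Box w,w\rangle=\|\nabla^{0,1}w\|^2+k\|w\|^2+\langle\operatorname{Ric}w,w\rangle .$$
So $\Box\geq k-C$. Take $w=\alpha s$ with $s$ holomorphic of unit norm. Then $\nabla^{0,1}w=(\nabla^{0,1}\alpha)s$ is bounded in $L^2$, and hence
$$\langle\Box w,w\rangle=k\|w\|^2+O(1),\qquad\langle\Box^{-1}w,w\rangle\leq k^{-1}\|w\|^2+Ck^{-2}.$$
Since $w$ is $\bar\partial_x$-closed,
$$\|B_\alpha s-k^{-1}\bar\partial_x^*w\|^2=\langle\Box^{-1}w,w\rangle-2k^{-1}\|w\|^2+k^{-2}\langle\Box w,w\rangle .$$
The right-hand side is at most $Ck^{-2}$. As $\bar\partial_x^*w=-\nabla_{\alpha^\sharp}s+(\bar\partial^*\alpha)s$, this proves the first formula.

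The right-hand side is also non-negative. Therefore
$$\|B_\alpha s\|^2=\langle\Box^{-1}w,w\rangle=k^{-1}\|w\|^2+O(k^{-2}).$$
This is the second formula for $\alpha'=\alpha$, and polarisation gives the general case. ∎

Put $v_j=(d\bar z_j)^\sharp$. These vector fields span $T^{1,0}X$ at each point. They are divergence-free, because $\bar z_j$ is antiholomorphic and so harmonic. The J-equation says that $\sum|d\bar z_j|^2=c$.

**Proposition 10.** *For smooth functions $f$ and $f'$,*
$$\beta_j=k^{-1}\nabla_{v_j}\Pi+O(k^{-1}),\qquad\sum\beta_j^*\beta_j=ck^{-1}\Pi+O(k^{-2}),\tag{5}$$
$$T_fT_{f'}=T_{ff'}+O(k^{-1}),\qquad kD_jT_f=-T_{v_jf}+O(k^{-1}),\tag{6}$$
*where $D_j$ is the covariant derivative on $\operatorname{End}E_k$ in the direction $\partial/\partial x_j$.*

*Proof.* Equation (5) follows from (4) and Lemma 9. For (6), equations (3) and (4) give
$$T_{ff'}-T_fT_{f'}=B_{\bar\partial\bar f}^*B_{\bar\partial f'},\qquad D_jT_f=\Pi\,\partial_j(\Pi f\,\Pi)\,\Pi=\Pi f\beta_j=-B^*_{\bar\partial\bar f}B_{d\bar z_j}.$$
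Now apply Lemma 9 again. ∎

We write $\bar D_j$ for the derivative in the direction $\partial/\partial\bar x_j$. Taking adjoints in (6) gives $k\bar D_jT_f=-T_{\bar v_jf}+O(k^{-1})$.

## 3 Strategy of the proof of Theorem 2

After a twist, $V$ is a subsheaf of $\mathcal O^m$. A destabilising subsheaf of $\Phi_kV$ is then a subsheaf $F_k\subset E_k^m$ of slope at least $\mu(E_k)-Ck^{-2}$. By (5), $E_k$ is Hermitian–Einstein up to an error $O(k^{-2})$. The Chern–Weil formula therefore shows that the projection onto $F_k$ has Rayleigh quotient $O(k^{-2})$ for the Hessian of Donaldson's functional.

In §§4–5 we prove that all such endomorphisms are asymptotically Toeplitz. In §6 we deduce that $F_k$ is not negligible, and that the limiting symbol is the projection onto a subsheaf of $\mathcal O^m$.

This metric approximation sees slopes only to order $k^{-2}$, whereas Gieseker stability involves every term of the Hilbert polynomial. So in §7 we improve it to an algebraic statement: $F_k$ differs by negligible sheaves from the transform of a subsheaf $W_k\subset\mathcal O^m$, with the $W_k$ in a bounded family. In §8 we check that replacing $F_k$ by the transform of $W_k\cap V$ can only make it more destabilising.

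## 4 A collection of estimates

Fix $m$. From now on operators act on $\mathbb C^m$-valued sections and functions on $X$ are $m\times m$ matrices. Proposition 10 applies entry by entry.

We consider families of operators $Y_x$ with smooth kernels $Y_x(y,y')$, satisfying $Y_x=Y_x\Pi_x$ and $Y_{x+\xi}=u_\xi Y_xu_\xi^{-1}$. Sections of $\operatorname{End}E_k^m$ are examples. Put
$$\|Y\|^2=k^{-n}\int_{\hat A}|Y_x|^2,\qquad h_x(Y)(y)=k^{-n}Y_x(y,y),\qquad H(Y)=\int_{\hat A}h_x(Y).$$
We call $H(Y)$ the *symbol* of $Y$. On sections of $\operatorname{End}E_k^m$, the map $H$ is adjoint to $T$:
$$\langle S,T_f\rangle=\langle H(S),f\rangle_{L^2}.$$

**Lemma 11.** *Uniformly in $Y$,*
$$\|H(Y)\|^2_{L^2}\leq\int_{\hat A}\|h_x(Y)\|_{L^2}^2\leq(1+o(1))\|Y\|^2.$$
*For each $f\in L^2$, we have $\|T_f\|\to\|f\|_{L^2}$ and $H(T_f)\to f$ in $L^2$.*

*Proof.* The adjoint of $Y_x(y,y')$ is holomorphic in $y'$, so
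$$|Y_x(y,y)|^2\leq\rho_k(y)\int_X|Y_x(y,\cdot)|^2.$$
Integrating and using (2) gives the inequalities. By duality, $T$ has norm at most $1+o(1)$.

For smooth $f$, equations (6) and (2) give $\|T_f\|\to\|f\|$. This extends to $L^2$ by density. Finally, $\langle H(T_f),f\rangle=\|T_f\|^2\to\|f\|^2$ and $\limsup\|H(T_f)\|\leq\|f\|$, which together give $H(T_f)\to f$. ∎

Let $S$ be a Hermitian section of $\operatorname{End}E_k^m$ of class $L^2_1$, and let $f$ be a Hermitian function. The two Hessians, the first rescaled, are
$$\mathcal Q_k(S)=k^2\sum\|\bar D_jS\|^2=k^2\sum\|D_jS\|^2,\qquad\mathcal Q(f)=\sum\|\bar v_jf\|^2_{L^2}.$$
Differentiating $S=\Pi S\Pi$, and noting that $S\beta_j=0$, splits the derivative of $S$ into tangential and normal parts:
$$\partial_jS=D_jS+\beta_jS.\tag{7}$$
Our first use of (7) corresponds to Fine's estimate for the derivatives of the symbol in [Fi, §6.2].

**Proposition 12.** *There is a constant $C$ such that $\|H(S)\|^2_{L^2_1}\leq C\left(\mathcal Q_k(S)+\|S\|^2\right)$.*

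*Proof.* The function $x\mapsto S_x(y,y)$ is periodic, so $H(\partial_jS)=0$. By (5), $\beta_j=k^{-1}\nabla_{v_j}\Pi+R_j$ with $R_j=O(k^{-1})$. The kernel of $S$ is antiholomorphic in its second variable, so $H(\nabla_{v_j}S)=v_jH(S)$. Applying $H$ to (7) therefore gives
$$v_jH(S)=-kH(D_jS)-kH(R_jS).$$
Lemma 11 bounds the right-hand side. Since $H(S)$ is Hermitian and the $v_j$ span $T^{1,0}X$, this controls all first derivatives of $H(S)$. ∎

To compare the norms of $S$ and $H(S)$ we need an uncertainty principle with a remainder term. Let $\operatorname{dist}$ be the distance on $A$ defined by $\sum|z_j|^2$. Let $c_0>0$ be the least eigenvalue of $\theta$ with respect to $\omega$ over all of $X$.

**Lemma 13.** *There is a sequence $\epsilon_k\to0$ such that for all $x$, all $y'\in X$ and all $s\in(E_k)_x$,*
$$k\int_X\operatorname{dist}(\cdot,y')^2|s|^2\ \geq\ (c-\epsilon_k)\|s\|^2+c_0\left(\|s\|^2-k^{-n}|s(y')|^2\right).$$

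*Proof.* Otherwise there are $\epsilon>0$, unit sections $s_k$ and a convergent sequence of points $y_k$ for which the inequality fails with $\epsilon$ in place of $\epsilon_k$. In particular the left-hand side is bounded.

Choose coordinates $y$ centred at $y_k$ in which, at the origin, $\omega_{a\bar b}$ is the identity and $\theta$ is diagonal. Choose a holomorphic frame of $L^k\otimes\mathcal P_x$ with squared norm $\exp(-k|y|^2+O(k|y|^3))$. In the variable $w=\sqrt k\,y$, the section $k^{-n/2}s_k$ becomes a holomorphic function $f_k$. By Montel's theorem a subsequence converges locally uniformly to an entire function $f$.

Since $X$ is embedded in $A$, $\operatorname{dist}$ is comparable to the Riemannian distance on $X$. So the mass of $s_k$ outside $\{|w|\leq R\}$ is at most $CR^{-2}$. Hence $f$ has norm one for the Gaussian measure $d\gamma=\pi^{-n}e^{-|w|^2}dw$.

Let $\theta_1,\dots,\theta_n$ be the eigenvalues of $\theta$ at the limit point, so that $\sum\theta_a=c$. Let $f_I$ be the coefficients of $f$ in the orthonormal basis of monomials. By Fatou's lemma, the lower limit of the left-hand side is at least
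$$\int\sum_a\theta_a|w_a|^2|f|^2\,d\gamma=\sum_I\Big(c+\sum_a\theta_aI_a\Big)|f_I|^2\geq c+c_0\left(1-|f(0)|^2\right).$$
Since $k^{-n}|s_k(y_k)|^2\to|f(0)|^2$, this is a contradiction. ∎

**Proposition 14.** *If $\|S_k\|$ and $\mathcal Q_k(S_k)$ are bounded then $\|S_k\|^2\leq\|H(S_k)\|_{L^2}^2+o(1)$.*

*Proof.* Write $S=S_k$. The two terms in (7) are orthogonal, so by (5),
$$k\sum\|\partial_jS\|^2=c\|S\|^2+O(k^{-1}).\tag{8}$$

Fix $y,y'\in X$. Under translation by a lattice vector $\xi$, the function $x\mapsto S_x(y,y')$ is multiplied by $u_\xi(y-y')$. It therefore has a Fourier expansion in the functions $\exp(\bar x\cdot\zeta-x\cdot\bar\zeta)$, where $\zeta$ runs over the lifts of $y-y'$ to $\mathbb C^g$. On such a function $\partial_j$ acts as multiplication by $-\bar\zeta_j$. Thus
$$\int_{\hat A}\sum|\partial_jS_x(y,y')|^2\geq\operatorname{dist}(y,y')^2\int_{\hat A}|S_x(y,y')|^2 .$$
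Integrate over $y$ and $y'$, and apply Lemma 13 to the entries of $S_x(\cdot,y')$. This gives
$$k\sum\|\partial_jS\|^2\geq(c-\epsilon_k)\|S\|^2+c_0\Big(\|S\|^2-\int_{\hat A}\|h_x(S)\|^2\Big).$$
Comparison with (8) shows that $\|S\|^2\leq\int_{\hat A}\|h_x(S)\|^2+o(1)$.

Finally, the Poincaré inequality on $\hat A$, Lemma 11 and (8) give
$$\int_{\hat A}\|h_x(S)-H(S)\|^2\leq C\sum\int_{\hat A}\|h_x(\partial_jS)\|^2=O(k^{-1}).\qquad∎$$

## 5 Convergence of the eigenvalues

For sections $S_k$ of $\operatorname{End}E_k^m$ and $\sigma\in L^2$, we write $S_k\to\sigma$ to mean that $\|S_k-T_\sigma\|\to0$.

**Lemma 15.** *Suppose that $S_k\to\sigma$.*

1. *We have $H(S_k)\to\sigma$ in $L^2$ and $\|S_k\|\to\|\sigma\|$.*
2. *If $f$ is smooth then $S_kT_f\to\sigma f$.*
3. *If $\|S_k'\|$ is bounded and $H(S_k')$ converges weakly to $\sigma'$, then $\langle S_k',S_k\rangle\to\langle\sigma',\sigma\rangle$.*

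*Proof.* In each part we may replace $S_k$ by $T_\sigma$. Part 1 is then Lemma 11. Part 2 follows from (6) when $\sigma$ is smooth, and in general by density. Part 3 holds because $H$ is adjoint to $T$. ∎

**Proposition 16.** *Let $S_k$ be Hermitian, with $\|S_k\|$ and $\mathcal Q_k(S_k)$ bounded. Along a subsequence, $S_k\to\sigma$ for some $\sigma\in L^2_1$. Moreover $H(-k\bar D_jS_k)$ converges weakly to $\bar v_j\sigma$, and*
$$\mathcal Q(\sigma)\leq\liminf\mathcal Q_k(S_k).$$

*Proof.* By Proposition 12 and Rellich's theorem, we may assume that $H(S_k)$ converges in $L^2$ to some $\sigma\in L^2_1$. By Proposition 14 and Lemma 11,
$$\|S_k-T_\sigma\|^2=\|S_k\|^2-2\langle H(S_k),\sigma\rangle+\|T_\sigma\|^2\to0 .$$
For smooth $f$, integration by parts on $\hat A$ and (6) give
$$\langle-k\bar D_jS_k,T_f\rangle=\langle S_k,kD_jT_f\rangle\to-\langle\sigma,v_jf\rangle=\langle\bar v_j\sigma,f\rangle .$$
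The last equality holds because $v_j$ is divergence-free. The symbols $H(-k\bar D_jS_k)$ are bounded in $L^2$, so this proves their weak convergence. The inequality then follows from Lemma 11 and the weak lower semicontinuity of the norm. ∎

*Proof of Theorem 3.* Take $m=1$. For smooth real $f$, equation (6) and Lemma 11 give $\|T_f\|\to\|f\|$ and $\mathcal Q_k(T_f)\to\mathcal Q(f)$. Let $f$ range over the span of the first $i+1$ eigenfunctions. The min-max principle gives $\limsup k^2\nu_{i,k}\leq\lambda_i$.

Conversely, pass to a subsequence along which $k^2\nu_{i,k}$ tends to its lower limit $\nu$. By Proposition 16 and Lemma 15, we may assume that the first $i+1$ orthonormal eigensections converge to orthonormal functions. On their span, $\mathcal Q(f)\leq\nu\|f\|^2$. Hence $\lambda_i\leq\nu$. ∎

## 6 An asymptotic upper bound on degrees

For a coherent sheaf $F$ on $\hat A$, put
$$e_k(F)=k^{2-n}\big(\deg F-\mu(E_k)\operatorname{rk}F\big).$$
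Let $K_k=-k^2\left(\sum\beta_j^*\beta_j+\mu(E_k)\right)$, an endomorphism of $E_k$ which we let act diagonally on $E_k^m$. By (5) it is bounded in operator norm, and its trace integrates to zero. If $F\subset E_k^m$ is saturated, with projection $\pi$, the Chern–Weil formula reads
$$e_k(F)=\langle\pi,K_k\rangle-\mathcal Q_k(\pi).\tag{9}$$
An arbitrary subsheaf has the same projection as its saturation, and satisfies (9) with $\leq$ in place of equality.

### 6.1 Negligible subsheaves and quotients

**Proposition 17.** *Let $F_k$ be a negligible sequence of sheaves of positive rank. Then $k^2(\mu(F_k)-\mu(E_k))$ tends to $-\infty$ if the $F_k$ are subsheaves of $E_k^m$, and to $+\infty$ if they are quotients of $E_k^m$.*

*Proof.* For a subsheaf, let $\pi_k$ be its projection. For a quotient, let $\pi_k$ be the projection orthogonal to the kernel. In both cases $\|\pi_k\|^2=k^{-n}\operatorname{rk}F_k\to0$ and $|\langle\pi_k,K_k\rangle|\leq C\|\pi_k\|^2$.

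Put $S_k=\pi_k/\|\pi_k\|$. By (9), applied to the subsheaf or to the kernel, the quantity in the statement is at most $C-\mathcal Q_k(S_k)$ in the first case and at least $\mathcal Q_k(S_k)-C$ in the second. So it suffices to show that $\mathcal Q_k(S_k)\to\infty$.

If not, Proposition 16 gives a subsequence with $S_k\to\sigma$ and $\|\sigma\|=1$. The symbols $H(S_k)$ are positive semi-definite, hence so is $\sigma$. But
$$\int_X\operatorname{tr}\sigma=\lim\langle S_k,1\rangle=\lim\|\pi_k\|=0.$$
Thus $\sigma=0$, which is a contradiction. ∎

### 6.2 Limits of subsheaves

Consider the closed form
$$\Omega=c\,\frac{\omega^{n-1}}{(n-1)!}-\theta\wedge\frac{\omega^{n-2}}{(n-2)!},$$
where the second term is omitted if $n=1$. Put $\deg_\Omega W=c_1(W)\cdot[\Omega]$. Diagonalising $\theta$ with respect to $\omega$ and using the J-equation shows that, for any $(1,1)$-form $\gamma=\frac i{2\pi}\gamma_{a\bar b}\,dy^a\wedge d\bar y^b$,
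$$\gamma\wedge\Omega=\sum_j\gamma_{a\bar b}\,v_j^a\,\overline{v_j^b}\ \frac{\omega^n}{n!}.\tag{10}$$
In particular $\Omega$ is strictly positive. So a bound on the $\Omega$-degree of an effective divisor gives a bound on its $L$-degree.

**Lemma 18.** *For a coherent sheaf $W$ on $X$, we have $e_k(\Phi_kW)=\deg_\Omega W+O(k^{-1})$. If $W\subset\mathcal O^m$ is saturated, with projection $\sigma$, then $\deg_\Omega W=-\mathcal Q(\sigma)$.*

*Proof.* By Riemann–Roch, the polynomial $R=P_W-(\operatorname{rk}W)P_{\mathcal O}$ equals $c_1(W)\cdot(kL+t\Theta)^{n-1}/(n-1)!$ plus terms of lower total degree. By (1),
$$k^{n-2}e_k(\Phi_kW)=-\partial_tR(k,0)-\mu(E_k)R(k,0).$$
Since $\mu(E_k)=-c/k+O(k^{-2})$, the first claim follows.

The first Chern form of $W\subset\mathcal O^m$ has components $-\operatorname{tr}(\partial_a\sigma\,\partial_{\bar b}\sigma)$. The second claim now follows from (10). ∎

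Fix an integer $a$ and let $F_k\subset\Phi_k((L^a)^m)=E_{k+a}^m$. We say that $F_k$ *converges* to a saturated subsheaf $W\subset(L^a)^m$ if the corresponding projections converge in the sense of §5. In this case $\operatorname{rk}F_k/N_k\to\operatorname{rk}W$.

**Proposition 19.** *Let $V\subset(L^a)^m$ be a subbundle, and let $F_k\subset\Phi_kV$ be subsheaves with $e_k(F_k)\geq-C_0$. Then a subsequence converges to a saturated subsheaf $W\subset V$ with $\deg_\Omega W\geq-C_0$.*

It will be important that the constant in the conclusion is the same as in the hypothesis, whatever $a$ and $m$ may be.

*Proof.* Suppose first that $a=0$. By (9), the projections $\pi_k$ have $\mathcal Q_k(\pi_k)$ bounded. So we may assume that $\pi_k\to\sigma$ as in Proposition 16.

Both $\sigma$ and $1-\sigma$ are limits of positive semi-definite symbols. Also $\langle\sigma,1-\sigma\rangle=\lim\langle\pi_k,1-\pi_k\rangle=0$. Hence $\sigma$ is a projection. Next, $(1-\pi_k)\bar D_j\pi_k=0$, so for every smooth $f$, Lemma 15 gives
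$$0=\langle-k\bar D_j\pi_k,(1-\pi_k)T_f\rangle\to\langle\bar v_j\sigma,(1-\sigma)f\rangle .$$
Therefore $(1-\sigma)\bar\partial\sigma=0$. By Theorem 7, $\sigma$ is the projection onto a saturated subsheaf $W$. Each $H(\pi_k)$ has image in $V$, so $W\subset V$.

Since $K_k$ acts diagonally and $\operatorname{tr}\sigma$ is constant, $\langle T_\sigma,K_k\rangle=0$. Thus $\langle\pi_k,K_k\rangle\to0$. Now (9), Proposition 16 and Lemma 18 give
$$\limsup e_k(F_k)\leq-\mathcal Q(\sigma)=\deg_\Omega W.$$

For general $a$, we use the identity
$$e_k(F_k)=\Big(\frac k{k+a}\Big)^{2-n}e_{k+a}(F_k)+\frac{\operatorname{rk}F_k}{N_{k+a}}\,e_k(E_{k+a}).$$
By Lemma 18, $e_k(E_{k+a})\to\deg_\Omega L^a$. So $e_{k+a}(F_k)$ is bounded below and the previous case gives a limit $W_0\subset\mathcal O^m$. The identity then shows that $\limsup e_k(F_k)\leq\deg_\Omega(W_0\otimes L^a)$. We take $W=W_0\otimes L^a$. ∎

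**Lemma 20.** *Suppose that $F_k\subset E_{k+a}^m$ converges to $W$ and that $F_k'\subset E_{k+a}^{m'}$ converges to $W'$. If a constant matrix $\gamma$ maps $F_k$ into $F_k'$ for all $k$, then it maps $W$ into $W'$.*

*Proof.* We have $\langle\gamma\pi_k\gamma^*,1-\pi_k'\rangle=0$. By Lemma 15, in the limit $\|(1-\sigma')\gamma\sigma\|^2=0$. ∎

## 7 Approximation by transforms of subsheaves

This section proves the algebraic approximation described in §3.

**Proposition 21.** *Let $F_k\subset E_k^m$ be subsheaves with $e_k(F_k)\geq-C_0$. After passing to a subsequence, $\operatorname{rk}F_k/N_k$ tends to an integer $s$, and there are integers $d,p$ and homomorphisms*
$$\alpha_k\colon\mathcal O^m\to(L^d)^p$$
*such that $\ker\alpha_k$ has rank at most $s$ and $\alpha_k(F_k)$ is negligible.*

The proof is a dimension count, in the spirit of Siegel's proof of the algebraic dependence of meromorphic functions. We show that few homomorphisms $\mathcal O^m\to L^d$ can be independent on $F_k$, modulo those with negligible image.

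### 7.1 Independent systems

By Proposition 19, we may assume that $F_k$ converges to a sheaf of rank $s$. If $s=0$ we take $\alpha_k$ to be the identity, so assume $s>0$.

By Lemma 8 there is an integer $d_0$ such that $L^{d_0}(-\Delta)$ has a non-zero section whenever $\Delta$ is an effective divisor with $\deg_\Omega\Delta\leq C_0$. Fix $d$ so large that $L^d$ is globally generated and
$$sN_{d+d_0}<(s+1)N_d.\tag{11}$$
Fix also an embedding of $\mathcal O^m$ as a subbundle of some $(L^d)^{m'}$. We use it to apply Proposition 19 to the bundles $\mathcal O^m\oplus(L^d)^M$.

Let $U=\operatorname{Hom}(\mathcal O^m,L^d)$. Given $\phi\in U^M$, let $\Gamma_k(\phi)\subset E_k^m\oplus E_{k+d}^M$ be the graph of $\phi$ over $F_k$. It is isomorphic to $F_k$. So for *any* sequence $\phi_k$, bounded or not, a subsequence of the $\Gamma_k(\phi_k)$ converges to a sheaf
$$W\subset\mathcal O^m\oplus(L^d)^M$$
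of rank $s$, with $\deg_\Omega W\geq-C_0$.

A sequence $\phi_k\in U^M$, defined for infinitely many of our $k$, will be called an *independent system of length $M$* if $\Gamma_k(\phi_k)$ converges to a sheaf $W$ with the following two properties.

- The projection $W\to\mathcal O^m$ is injective.
- The $M$ projections $W\to L^d$ are linearly independent over $\mathbb C$.

Independent systems of length zero exist.

**Lemma 22.** *The length of an independent system is at most $sN_{d+d_0}$.*

*Proof.* Projection to suitable coordinates gives an injection $W\to\mathcal O^s$. Its determinant vanishes on an effective divisor $\Delta$ with $\deg_\Omega\Delta=-\deg_\Omega W\leq C_0$. By Cramer's rule, $W^*$ is a subsheaf of $\mathcal O(\Delta)^s$, and hence of $(L^{d_0})^s$. Thus $\dim\operatorname{Hom}(W,L^d)\leq sN_{d+d_0}$. ∎

Fix an independent system $\phi_k$ of maximal length $M$, with limit $W$. From now on $k$ runs through the values for which $\phi_k$ is defined. For $b\in\mathbb C^M$, write $b\cdot\phi_k\in U$ for the corresponding combination of the components of $\phi_k$.

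**Lemma 23.** *For every $u\in U$ there are vectors $b_k\in\mathbb C^M$ such that $(u-b_k\cdot\phi_k)(F_k)$ is negligible.*

*Proof.* For $t>0$ and $b\in\mathbb C^M$, consider the graph
$$G_k(t,b)=\Gamma_k\big(\phi_k,\ t(u-b\cdot\phi_k)\big).$$
Let $\pi$ be its orthogonal projection, let $q$ be the projection to the last summand $E_{k+d}$, and put
$$\psi_k(t,b)=N_k^{-1}\int_{\hat A}|q\pi|^2 .$$
At a general point of $\hat A$, let $\tau_i$ be the singular values of $u-b\cdot\phi_k$, regarded as a map on the fibre of $\Gamma_k(\phi_k)$. The integrand is then $\sum t^2\tau_i^2/(1+t^2\tau_i^2)$. So $\psi_k$ is non-decreasing in $t$. By dominated convergence it is continuous, and
$$\lim_{t\to0}\psi_k(t,b)=0,\qquad\lim_{t\to\infty}\psi_k(t,b)=N_k^{-1}\operatorname{rk}\,(u-b\cdot\phi_k)(F_k).\tag{12}$$

Fix $0<\eta<1$. We claim that there are $k_1$ and $R$ with the following property.

$(*)$ *If $k\geq k_1$ and $\psi_k(t,b)\leq\eta$, then $\psi_k(2t,\,b+b'/t)\leq\eta$ for some $b'$ with $|b'|\leq R$.*

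Suppose not. Then for infinitely many $k$ there are pairs $(t_k,b_k)$ with $\psi_k(t_k,b_k)\leq\eta$, but with $\psi_k(2t_k,b_k+b'/t_k)>\eta$ for all $|b'|\leq R_k$, where $R_k\to\infty$. We may assume that $G_k(t_k,b_k)$ converges to a sheaf $W'$ of rank $s$, with projection $\sigma'$.

The limit of $\psi_k(t_k,b_k)$ is the mean value of $|q\sigma'|^2$ over $X$. This is less than $1$, so $W'$ does not contain the last summand $L^d$. Being saturated, $W'$ therefore meets this summand trivially. By Lemma 20, forgetting the last summand maps $W'$ into $W$, and we have just seen that this map is injective.

The sheaves $W'$ and $W$ have the same rank. So $W'\to\mathcal O^m$ is injective, and the first $M$ projections $W'\to L^d$ are independent. Since $M$ is maximal, the last projection must be a linear combination of these. Let $b'\in\mathbb C^M$ be its vector of coefficients.

Let $\gamma$ be the constant invertible matrix which replaces the last coordinate $w_{M+1}$ by $2\left(w_{M+1}-\sum_{i\leq M}b_i'w_i\right)$ and fixes the others. It carries $G_k(t_k,b_k)$ onto $G_k(2t_k,b_k+b'/t_k)$. By Lemma 20, applied to $\gamma$ and $\gamma^{-1}$, every subsequential limit of the latter sheaves equals $\gamma W'$. The last coordinate vanishes on $\gamma W'$, so $\psi_k(2t_k,b_k+b'/t_k)\to0$. This contradiction proves $(*)$.

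Now fix $k\geq k_1$. By (12) there is a $t_0>0$ with $\psi_k(t_0,0)\leq\eta$. Iterating $(*)$ gives vectors $b^{(i)}$ with
$$\psi_k(2^it_0,b^{(i)})\leq\eta,\qquad|b^{(i+1)}-b^{(i)}|\leq2^{-i}R/t_0 .$$
These converge to some $b$. By monotonicity and continuity, $\psi_k(t,b)\leq\eta$ for every $t$. So by (12), $(u-b\cdot\phi_k)(F_k)$ has rank at most $\eta N_k$. Since $\eta$ was arbitrary, the minimum of this rank over all $b$ is $o(k^n)$. ∎

### 7.2 The proof of Proposition 21

Apply Lemma 23 to each element of a basis of $U$. Let $\alpha_k$ be the homomorphism whose components are the resulting elements $u-b_k\cdot\phi_k$. There are $p=mN_d$ of these, so $\alpha_k(F_k)$ is negligible.

Let $U_k\subset U$ be the span of the components of $\alpha_k$. Together with the components of $\phi_k$, it spans $U$. By Lemma 22 and (11),
$$\dim U_k\geq mN_d-M>(m-s-1)N_d .$$
Suppose that $\ker\alpha_k$ had rank at least $s+1$. Then $U_k\subset H^0(L^d)^m$ would span a space of dimension at most $m-s-1$ over the function field of $X$. Projection to some $m-s-1$ of the factors would then be injective on $U_k$, contradicting the inequality above. ∎

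## 8 Completing the proof of Theorem 2

*Proof of part 1.* Twisting the family by a power of $L$ merely shifts $k$. So by Lemma 8 we may assume that all its members are subsheaves of $\mathcal O^m$. We treat stability, and indicate the changes for semistability in brackets.

Suppose first that a member $V$ is not $(L,\Theta)$-stable [semistable]. Then some saturated $0\neq W\subsetneq V$ has $\mu_k(W)\geq\mu_k(V)$ [$>$] for large $k$. By Lemma 18,
$$\frac{\deg_\Omega W}{\operatorname{rk}W}\geq\frac{\deg_\Omega V}{\operatorname{rk}V}.$$
The class $-c_1(W)$ is effective, so the $L$-degree of $W$ is bounded below. By Lemma 8, all such $W$ lie in one bounded family. Only finitely many rational functions $\mu_k(W)-\mu_k(V)$ therefore occur, and each has constant sign for $k$ beyond a single threshold. Beyond that threshold, enlarged as in part 1 of Lemma 8, the subbundle $\Phi_kW$ shows that $\Phi_kV$ is not stable [semistable].

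For the converse we argue by contradiction. Suppose that for infinitely many $k$ there are an $(L,\Theta)$-stable [semistable] member $V_k$ and a subsheaf $F_k\subset\Phi_kV_k$, with $0<\operatorname{rk}F_k<\operatorname{rk}\Phi_kV_k$, such that $\delta_k(F_k)\geq0$ [$>0$]. Here
$$\delta_k(F)=\deg F-\mu_k(V_k)\operatorname{rk}F.$$
By Lemma 18, $\mu_k(V_k)-\mu(E_{k+a})=O(k^{-2})$ for each fixed $a$. In particular $e_k(F_k)$ is bounded below.

Pass to a subsequence and take $s$ and $\alpha_k$ as in Proposition 21. Put $W_k=V_k\cap\ker\alpha_k$. These are saturated subsheaves of the $V_k$ of rank at most $s$, and they form a bounded family. There is an exact sequence
$$0\to F_k\cap\Phi_kW_k\to F_k\to\alpha_k(F_k)\to0 .$$
Let $G_k=\Phi_kW_k/(F_k\cap\Phi_kW_k)$. Then
$$\delta_k(F_k)=\delta_k(\Phi_kW_k)-\delta_k(G_k)+\delta_k(\alpha_k(F_k)).\tag{13}$$

The sheaves $\alpha_k(F_k)\subset E_{k+d}^p$ are negligible. By Proposition 17, for large $k$ we have $\delta_k(\alpha_k(F_k))\leq0$, with strict inequality unless $\alpha_k(F_k)=0$.

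The sheaves $G_k$ are also negligible. Indeed, $F_k\cap\Phi_kW_k$ has rank $sN_k+o(k^n)$, while $\Phi_kW_k$ has rank at most $sN_k+o(k^n)$. By Lemma 8 there are fixed $a$ and $r$ such that $\Phi_kW_k$, and hence $G_k$, is a quotient of $E_{k-a}^r$ for large $k$. By Proposition 17, $\delta_k(G_k)>0$ for large $k$ whenever $G_k$ has positive rank. If $G_k$ is a torsion sheaf then $\delta_k(G_k)=\deg G_k\geq0$.

Thus (13) gives
$$\delta_k(\Phi_kW_k)\geq\delta_k(F_k)\geq0\quad[>0].$$
If $W_k=0$ then $\alpha_k(F_k)\cong F_k$ is non-zero. If $W_k=V_k$ then $G_k$ has positive rank. In either case the first inequality would be strict while $\delta_k(\Phi_kW_k)=0$, which is impossible.

So $0\neq W_k\subsetneq V_k$ and $\mu_k(W_k)\geq\mu_k(V_k)$ [$>$]. Only finitely many pairs of polynomials $(P_{W_k},P_{V_k})$ occur, so one pair satisfies this inequality for infinitely many $k$. This contradicts the $(L,\Theta)$-stability [semistability] of the corresponding $V_k$. ∎

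*Proof of part 2.* For large $k$, $\Phi_k(V\otimes\mathcal O_Z)$ is a quotient bundle of $\Phi_kV$. The sheaf $V\otimes\mathcal O_Z$ has positive generic rank along $Z$. By (1) and Riemann–Roch,
$$\mu_k(V\otimes\mathcal O_Z)=-\frac{c_Z}k+O(k^{-2}),\qquad\mu_k(V)=-\frac ck+O(k^{-2}).$$
If $c_Z>c$, this quotient has smaller slope than $\Phi_kV$ for all large $k$. ∎
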